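\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tS}{\tilde{S}}
\newcommand{\tSig}{\tilde{\Sigma}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Classification of the Rauzy--Veech groups of quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

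\begin{abstract}
We compute the plus and minus Rauzy--Veech groups of every connected component of every stratum of quadratic differentials with at most simple poles. There is no restriction on the genus or on the orders of the singularities. All of these groups have finite index in their ambient symplectic groups. We also compute the degree of a labelled Rauzy class of generalized permutations over its reduced class.
\end{abstract}

\maketitle

\section{Introduction}

The Rauzy--Veech group of a stratum component records how the cycles of its Rauzy diagram act on homology. Its size governs the Lyapunov spectrum of the Kontsevich--Zorich cocycle, as in the proof of simplicity by Avila and Viana \cite{AV}. For Abelian differentials these groups were computed by Avila, Matheus and Yoccoz \cite{AMY} and by Guti\'errez-Romo \cite{Gut19}. They always have finite index.

A quadratic differential gives rise to two such groups, called plus and minus. Guti\'errez-Romo \cite{Gut17} proved that, in positive genus, the plus group has finite index if there are at least three singularities, not all of even order. He proved the same for the minus group if, in addition, exactly two orders are odd. Bell, Delecroix, Gadre, Guti\'errez-Romo and Schleimer \cite{BDGGS} then showed that both groups are Zariski dense for every component, and deduced that both Lyapunov spectra are simple. A Zariski dense subgroup may have infinite index, and to our knowledge the finiteness of the index has remained open, for instance for the minimal strata $\Q(4g-4)$.

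In this article we determine both groups, acting on absolute homology, for all components. Our differentials have at most simple poles, are not global squares and have no marked regular points. Let $S$ be the underlying surface, $g$ its genus, $\Sigma$ the set of singularities and $O\subseteq\Sigma$ the set of those of odd order. Let $\tS$ be the orientation double cover, with involution $\iota$. The groups $\RV^\pm$ act on
\[
H^+=H_1(S;\Z)\qquad\text{and}\qquad H^-=\{x\in H_1(\tS;\Z):\iota x=-x\}.
\]
We write $\Sp(H^\pm)$ for the groups of automorphisms preserving the intersection forms. A Rauzy class also singles out a singularity $p_0$, the \emph{root}, which is the left endpoint of its polygons.

The answer involves the following invariants, discussed in Section \ref{ss:lattices}. The quotient of $H^-$ by $V^-=(1-\iota)H_1(\tS;\Z)$ is the $\F_2$-space of even subsets of $O$, modulo $O$. If $O=\emptyset$, the linear holonomy is a non-zero homomorphism $\eta\colon H^+\to\Z/2$. Its stabilizer in $\Sp(H^+)$ has a non-trivial character
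\[
\chi(f)=\eta\big((fa-a)/2\big),\qquad\text{where } a\in H^+ \text{ is Poincar\'e dual to $\eta$ modulo } 2.
\]
If all orders are divisible by $4$, winding numbers refine $\eta$ to a quadratic form $Q\colon H^+\to\Z/4$.

Finally, a hyperelliptic component \cite{Lan04} has $g\geq1$ and consists of double covers of spheres in $\Q(m_1,m_2,-1^N)$, where $m_i\geq-1$ may be zero. Let $x_i$ be the point of order $m_i$. The surface $S^+=S$ is branched over the $N$ poles and the $x_i$ with $m_i$ even. Let $S^-$ be the double cover branched over the $N$ poles and the $x_i$ with $m_i$ odd. Then $H^-\otimes\mathbb{Q}=H_1(S^-;\mathbb{Q})$.

\begin{thm}\label{thm:main}
For every Rauzy class of every component $\CC$ of a stratum of quadratic differentials, $\RV^+$ and $\RV^-$ have finite index in $\Sp(H^+)$ and $\Sp(H^-)$. If $\CC$ is not hyperelliptic, they are as follows.
\begin{itemize}
\item $\RV^-$ consists of all elements of $\Sp(H^-)$ whose action on $H^-/V^-$ is induced by a permutation of $\Sigma$ that preserves orders and fixes $p_0$. In particular, $\RV^-=\Sp(H^-)$ if $|O|\leq2$.
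\item If some order is odd, then $\RV^+=\Sp(H^+)$.
\item If all orders are even but not all are divisible by $4$, then $\RV^+=\Stab(\eta)$, of index $2^{2g}-1$, with one exception. If the orders of the zeros other than $p_0$ are pairwise distinct and all congruent to $2$ modulo $4$, then $\RV^+=\ker\chi$.
\item If all orders are divisible by $4$ and $g\geq4$, then $\RV^+=\Stab(Q)$, of index $2^{2g}(2^{2g}-1)$.
\item For the remaining strata $\Q(8)$ and $\Q(4,4)$, $\RV^+$ is the subgroup of index two in $\Stab(Q)$ described in Lemma \ref{lem:Q}. Its index in $\Sp(H^+)$ is $8064$.
\end{itemize}
If $\CC$ is hyperelliptic, let $A^\pm$ be the group of symplectic automorphisms of $H_1(S^\pm;\Z)$ whose reduction modulo $2$ is induced by a permutation of the $N$ poles. Then $\RV^-=A^-$. Moreover, $\RV^+=A^+$ if $O\neq\emptyset$, and $\RV^+=A^+\cap\ker\chi$ if $O=\emptyset$.
\end{thm}

In particular, the plus group is the whole symplectic group for $\Q(2,3,3)^{\mathrm{nonhyp}}$ and for all non-hyperelliptic components in genus two. For most of these, \cite{Gut17} gives at best a bound on the index. The proof also yields the monodromy groups, in which the root plays no role.

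\begin{cor}\label{cor:monodromy}
Let $\CC$ be non-hyperelliptic. The image of $\pi_1^{\mathrm{orb}}(\CC)$ in $\Sp(H^-)$ consists of all elements acting on $H^-/V^-$ as an order-preserving permutation of $O$. Its image in $\Sp(H^+)$ is $\Sp(H^+)$, $\Stab(\eta)$ or $\Stab(Q)$, according to whether the greatest common divisor of $4$ and the orders is $1$, $2$ or $4$. The only exception is $\Q(8)$, where it has index two in $\Stab(Q)$.
\end{cor}

As in \cite{Gut17}, our Rauzy classes are labelled. Forgetting the names of the letters gives the \emph{reduced} class. Boissy \cite{Boi13} computed the ratio of their cardinalities for Abelian differentials, and reported numerical evidence for the two values below in the quadratic case.

\begin{cor}\label{cor:degree}
For generalized permutations on $d$ letters representing $\CC$, the ratio between the cardinalities of a labelled Rauzy class and its reduced class is $d!$ if some singularity other than the root has even order. Otherwise it is $d!/2$.
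\end{cor}

The proof starts from the theorem of \cite{BDGGS} that the reduced Rauzy diagram carries the fundamental group of the rooted stratum. A relation in the diagram lets us pass to labelled classes. We then generate most of the monodromy by twists along flat cylinders, which also play a central role in the work of Calderon and Salter on Abelian strata \cite{CS}. We find these cylinders on one-cylinder surfaces, a tool taken from \cite{KZ,Lan08}. The algebra is modelled on Janssen's theory of vanishing lattices \cite{Jan}. Its main geometric input is a triple of cylinders, coming from a pillowcase, whose classes add up to zero modulo $2$.

Section \ref{sec:rv} expresses the Rauzy--Veech groups in terms of monodromy. Section \ref{sec:cyl} constructs cylinders and loops in strata, and Section \ref{sec:alg} contains the algebra. We prove Theorem \ref{thm:main} in Section \ref{sec:proof} and the corollaries in Section \ref{sec:cor}.

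\section{Rauzy--Veech induction}\label{sec:rv}

\subsection{Monodromy}
Let $\tSig\subset\tS$ be the preimage of $\Sigma$, and put $S^\circ=S\setminus\Sigma$ and $\tS^\circ=\tS\setminus\tSig$. The pullback of the differential $q$ to $\tS$ has a canonical square root $\omega$. Let $\Gamma$ be the image of $\pi_1^{\mathrm{orb}}(\CC)$ in the mapping class group of $(\tS,\tSig)$. Its elements commute with $\iota$, and the loop $e^{i\theta}q$ shows that $\iota\in\Gamma$.

Let $\Aut(\tSig)$ be the group of permutations of $\tSig$ that commute with $\iota$ and preserve the orders of the underlying singularities. The \emph{swap} at a singularity of even order is the transposition of its two preimages. For $f\in\Gamma$ put
\[
\varepsilon(f)=\sgn(f|_{\tSig})\sgn(f|_\Sigma).
\]
This is the determinant of $f$ on the anti-invariant functions on $\tSig$. As $f$ is symplectic on $H^-$, it is also the determinant of $f$ on the anti-invariant part of $H^1(\tS,\tSig;\R)$.

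\subsection{Generalized permutations}
We refer to \cite{BL} for details. A generalized permutation $\pi$ is a table of two rows in which each letter of an alphabet $\A$ occurs twice. A letter is \emph{mixed} if it occurs in both rows, and \emph{duplicate} otherwise. We assume that $\pi$ is irreducible and has duplicate letters in both rows. It then has a convex set of suspensions. These are surfaces glued from a polygon whose top and bottom sides are labelled by the two rows.

Lift the polygon to the sheet where $\omega=dz$ and orient its sides from left to right. Each entry of $\pi$ then carries a class in $H_1(\tS,\tSig;\Z)$. Write $w^*=-\iota w$. The two occurrences of a mixed letter carry the same class, and those of a duplicate letter carry classes $w$ and $w^*$. These classes and their images under $*$ generate $H_1(\tS,\tSig;\Z)$.

In a Rauzy move, the last letter of one row, with class $w$, \emph{wins} against the last letter of the other row, with class $l$. The entry $l$ is deleted and the last entry $w$ becomes $w-l$. The other occurrence of the winner is replaced by two entries:
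\begin{equation}\label{eq:move}
w\mapsto (w-l),\ l\quad\text{if it is mixed},\qquad w^*\mapsto l^*,\ (w-l)^*\quad\text{if it is duplicate}.
\end{equation}
In the second case, the move is allowed when the losing row contains a duplicate letter other than the loser. Geometrically, a triangle is cut from the polygon and glued back along the winning side.

The moves are the arrows of the \emph{Rauzy diagram}. A \emph{walk} may follow arrows in either direction. Let $\sigma$ be a permutation of $\A$. A walk from $\pi$ to the relabelled table $\sigma\pi$ is a loop in the reduced diagram. It acts on $H_1(\tS,\tSig;\Z)$, by comparing the initial and final classes in each position. The walks with $\sigma=1$ define the group $\RV(\pi)$, and $\RV^\pm$ are the induced groups on $H^\pm$. Thus we use the whole minus action, as in \cite{BDGGS}, and not only the part of it made explicit in \cite{Gut17}.

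Let $\CC_{\mathrm{root}}$ be the space of surfaces in $\CC$ with a chosen horizontal separatrix at a singularity of a prescribed order. We use the following results.

\begin{thm}[\cite{Boi12}, \cite{BDGGS}]\label{thm:root}
The space $\CC_{\mathrm{root}}$ is connected, and the generalized permutations representing it form a single reduced Rauzy class. The natural homomorphism from the fundamental group of the reduced Rauzy diagram to $\pi_1(\CC_{\mathrm{root}})$ is surjective.
\end{thm}

A horizontal separatrix of $q$ is the same thing as an outgoing horizontal separatrix of $\omega$, based at a point $\tilde p_0$ above $p_0$. The loop $e^{i\theta}\omega$ has trivial monodromy and cyclically permutes the outgoing separatrices at $\tilde p_0$. Hence the monodromy group of $\CC_{\mathrm{root}}$ is the stabilizer of $\tilde p_0$ in $\Gamma$.

\subsection{Relabellings}
Let $\NN$ be the set of all $\sigma$ for which some walk from $\pi$ to $\sigma\pi$ acts trivially on $H_1(\tS,\tSig;\Z)$. Relabelling commutes with Rauzy moves, so $\NN$ is a group. For the same reason it is the same group at all vertices of a labelled class.

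\begin{lem}\label{lem:hexagon}
Suppose that, at some vertex, a mixed letter $\xi$ is last in one row. Let $\beta$ be a duplicate letter of that row. Let $\alpha$ be a duplicate letter of the other row, with both occurrences after $\xi$. Then $\NN$ contains a $3$-cycle on $\{\xi,\alpha,\beta\}$.
\end{lem}

\begin{proof}
By symmetry, assume that $\xi$ is last in the bottom row. Let $\xi$ win until $\alpha$ is last in the top row. Writing $x,y,z$ for the classes of $\xi,\alpha,\beta$, we reach the table $\pi_0$ below. Capital letters denote possibly empty lists of classes and, inside sums, their totals. The list $R^*$ is obtained by reversing $R$ and starring its entries. Put
\[
u=y-C-x,\qquad v=z-R^*-u^*,\qquad w=x-R-y,
\]
so that $w^*=v-C^*-z$, and consider
\begin{align*}
\pi_0&=\begin{pmatrix}A\ x\ P\ y^*\ R\ y\\ B\ z\ K\ z^*\ C\ x\end{pmatrix},&
\pi_1&=\begin{pmatrix}A\ x\ P\ x^*\ C^*\ u^*\ R\ u\\ B\ z\ K\ z^*\end{pmatrix},\\
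\pi_2&=\begin{pmatrix}A\ x\ P\ x^*\ C^*\ u^*\\ B\ u^*\ R^*\ v\ K\ v^*\end{pmatrix},&
\pi_3&=\begin{pmatrix}A\ x\ P\ x^*\ C^*\ z\\ B\ z\ K\ v^*\ R^*\ v\end{pmatrix},\\
\pi_4&=\begin{pmatrix}A\ x\ P\ x^*\\ B\ z\ K\ z^*\ C\ w\ R^*\ w^*\end{pmatrix},&
\pi_5&=\begin{pmatrix}A\ w\ R\ y\ P\ y^*\\ B\ z\ K\ z^*\ C\ w\end{pmatrix}.
\end{align*}
By \eqref{eq:move}, there are sequences of allowed moves
\[
\pi_0\xrightarrow{\mathrm t}\pi_1\xrightarrow{\mathrm b}\pi_2\xleftarrow{\mathrm t}\pi_3\xrightarrow{\mathrm b}\pi_4\xrightarrow{\mathrm t}\pi_5\xleftarrow{\mathrm b}\pi_0,
\]
in which the indicated row wins throughout. The two reversed sequences have mixed winners, so they lie on directed cycles and stay in the Rauzy class.

This walk returns every class to its position, so it acts trivially. The six winners are $\alpha,\beta,\alpha,\beta,\xi,\beta$. At the end, $x,y,z$ are therefore labelled $\beta,\xi,\alpha$. No other label has changed.
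\end{proof}

\begin{lem}\label{lem:alt}
The group $\NN$ contains the alternating group of $\A$.
\end{lem}

\begin{proof}
The component $\CC$ contains a surface made of a single cylinder (Lemma \ref{lem:one}). Cut the cylinder along a saddle connection $\xi$ that crosses it and starts at a singularity of the order of the root. After applying a linear map, we obtain a suspension of a table whose top row begins with $\xi$ and whose bottom row ends with $\xi$. By Theorem \ref{thm:root}, our class contains such a table.

By Lemma \ref{lem:hexagon}, $\NN$ contains a $3$-cycle on $\{\xi,\alpha,\beta\}$ for every top duplicate $\alpha$ and bottom duplicate $\beta$. Fix $\alpha$ and $\beta$, and let $\mu\neq\xi$ be mixed. When $\xi$ wins, the rest of the top row is rotated. So we can reach a table of letters
\[
\begin{pmatrix}\xi\ P\ \alpha\ R\ \alpha\\ B\ \beta\ K\ \beta\ C\ \xi\end{pmatrix}\qquad\text{with $\mu$ in $P$.}
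\]
If $\mu$ occurs in $B$, let $\xi$ win until $\mu$ is last in the top row. If $\mu$ occurs in $C$, let $\alpha$ win until $\mu$ is last in the bottom row. If $\mu$ occurs in $K$, let $\alpha$ win against $C\xi$, then $\beta$ against everything after the second $\xi$, and then $\xi$ against $K\beta$. With bars denoting reversal, this gives
\[
\begin{pmatrix}\beta\ \bar K\ \xi\ P\ \xi\\ B\ \alpha\ \bar R\ \alpha\ C\ \beta\end{pmatrix},
\]
where $\mu$ is a top duplicate. In all three cases, Lemma \ref{lem:hexagon} gives a $3$-cycle on $\{\mu,\alpha,\beta\}$. The supports of our $3$-cycles form a connected cover of $\A$, so they generate the alternating group.
\end{proof}

\begin{prop}\label{prop:rv}
The group $\RV(\pi)$ is the image in homology of
\[
\{f\in\Gamma: f(\tilde p_0)=\tilde p_0\text{ and }\varepsilon(f)=1\}.
\]
Moreover, a walk from $\pi$ to $\sigma\pi$ with monodromy $f$ satisfies $\sgn\sigma=\varepsilon(f)$.
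\end{prop}

\begin{proof}
Evaluation on the sides identifies the anti-invariant part of $H^1(\tS,\tSig;\R)$ with a hyperplane in $\R^\A$. It is the kernel of the linear form ``sum of the top row minus sum of the bottom row''. A move acts on $\R^\A$ by an elementary matrix and takes this form to that of the new table. Hence the determinant of $f$ on the hyperplane is $\sgn\sigma$. This proves the last assertion and one inclusion.

Conversely, let $f$ fix $\tilde p_0$ and satisfy $\varepsilon(f)=1$. By Theorem \ref{thm:root}, it comes from a walk from $\pi$ to some $\sigma\pi$, and $\sigma$ is even. By Lemma \ref{lem:alt}, we can close this walk without changing its action.
\end{proof}

\section{Cylinders and surgeries}\label{sec:cyl}

\subsection{One-cylinder surfaces}
A \emph{cylinder curve} is a simple closed curve in $S^\circ$ that becomes the core of a flat cylinder after transport along some path in $\CC$. Such curves exist, since square-tiled surfaces are dense, and $\Gamma$ permutes them. Shearing the cylinder gives a loop in $\CC$ whose monodromy is the product of the Dehn twists along the two lifts of the curve. This \emph{cylinder twist} fixes $\tSig$ pointwise, so it lies in $\RV(\pi)$ by Proposition \ref{prop:rv}.

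\begin{lem}\label{lem:one}
Every cylinder curve $c$ is the core of a surface made of a single horizontal cylinder.
\end{lem}

\begin{proof}
This is a standard argument. Make $c$ horizontal, and shear the surface so that it has no vertical saddle connection. Every vertical separatrix then meets $c$. Cut along $c$, and along these separatrices up to their first intersection with $c$. We obtain rectangles with exactly one singularity on each vertical side.

The lengths of the separatrices may be changed to any positive numbers for which the two vertical sides of each rectangle have the same length. Deform them linearly until they all equal $1$. The midlines of the rectangles are now saddle connections, and their complement is a cylinder with core $c$.
\end{proof}

The horizontal saddle connections of such a surface form two cyclic words, on the top and on the bottom of the cylinder. We again speak of mixed and duplicate letters. Both words contain duplicate letters, because $q$ is not a square and the two words have the same length. There is a mixed letter if and only if $c$ is non-separating. Joining the two occurrences of a mixed letter $\mu$ gives a cylinder curve $\gamma_\mu$ that meets $c$ once.

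\begin{lem}\label{lem:pillow}
Let $\alpha$ be a top duplicate and $\beta$ a bottom duplicate. There are two cylinder curves $\gamma_{\alpha\beta}$ and $\gamma'_{\alpha\beta}$, each made of two segments across the cylinder, which match the occurrences of $\beta$ with those of $\alpha$ in the two possible ways. They have the following properties.
\begin{enumerate}
\item The curves $c,\gamma_{\alpha\beta},\gamma'_{\alpha\beta}$ are cores of cylinders on one and the same surface. Their pairwise intersection numbers are even, and their sum vanishes in $H_1(S^\circ;\F_2)$.
\item The lifts of $c$ and of all the $\gamma_\mu,\gamma_{\alpha\beta},\gamma'_{\alpha\beta}$ generate $H_1(\tS^\circ;\Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Add the same large number to the lengths of $\alpha$ and $\beta$, and rescale the circumference to $1$. Each occurrence of these letters now fills almost half of a boundary circle. The gluings have the form $t\mapsto t_\alpha-t$ and $t\mapsto t_\beta-t$ on $\R/\Z$. Consider a geodesic through $\beta$ and $\alpha$ that is displaced by $\tau$ on crossing the cylinder upwards. It closes up when $2\tau=t_\alpha-t_\beta$ in $\R/\Z$. The two solutions send the midpoint of a given occurrence of $\beta$ close to the midpoints of the two occurrences of $\alpha$. This gives the two curves.

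Remove from $S$ a regular neighbourhood of $\Sigma$ and of the other letters. What remains is a four-holed sphere. Our three curves lie in it and divide its boundary components into pairs in the three possible ways. This proves (1).

The surface $\tS^\circ$ consists of two open cylinders $Z_0,Z_1$, glued along open saddle connections. The quotient of $H_1(\tS^\circ;\Z)$ by the two cores is the first homology of the dual graph. Orient the edges of this graph upwards for $\omega$. A mixed letter gives a loop at each vertex. A top duplicate gives two edges from $Z_0$ to $Z_1$, and a bottom duplicate gives two edges from $Z_1$ to $Z_0$. The loops are the lifts of the $\gamma_\mu$. The four directed $2$-cycles above $(\alpha,\beta)$ are the lifts of $\gamma_{\alpha\beta}$ and $\gamma'_{\alpha\beta}$. These cycles generate the homology of the graph, which proves (2).
\end{proof}

\subsection{Non-hyperelliptic components}
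Call the strata $\Q(5,-1)$, $\Q(9,-1)$ and $\Q(4g-4)$, $g\geq3$, \emph{basic}. They are non-empty. The \emph{exceptional} strata are $\Q(9,-1)$, $\Q(6,3,-1)$, $\Q(3,3,3,-1)$, $\Q(12)$, $\Q(9,3)$, $\Q(6,6)$, $\Q(6,3,3)$ and $\Q(3,3,3,3)$. We use the classification of components, and their adjacencies, in the following form.

\begin{thm}[Lanneau \cite{Lan08}, Chen--M\"oller \cite{CM}]\label{thm:components}
A non-exceptional stratum has at most one non-hyperelliptic component. It has none if $g\leq2$ and there are no poles. An exceptional stratum has exactly two. The closure of each of them contains exactly one of the two components of $\Q(9,-1)$ or $\Q(12)$, according to the genus, and this correspondence is a bijection.
\end{thm}

\begin{prop}\label{prop:nonhyp}
Let $\CC$ be non-hyperelliptic, with $g\geq2$.
\begin{enumerate}
\item There are three non-separating cylinder curves with even pairwise intersection numbers whose sum vanishes in $H_1(S^\circ;\F_2)$.
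\item The map $\Gamma\to\Aut(\tSig)$ is surjective.
\item If $O=\emptyset$, the swap at any zero is induced by an element of $\Gamma$ that acts on $H^+$ as a power of the Dehn twist along a curve $b$ with $\eta(b)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
We first recall how to break up a zero; compare \cite{KZ,Lan08,BCGGM}. Let $X$ lie in a basic stratum, with $q=z^kdz^2$ on a small disc around its zero $p$. Let $k=\sum k_j$ with $k_j\geq-1$. For distinct $z_j$ near $0$, let $\omega'$ be a square root of $\prod(z-z_j)^{k_j}dz^2$. Above a collar of the boundary of the disc we can write $\omega'-\omega=r\nu+dh$, where the number $r$ and the anti-invariant function $h$ are small. Here $\nu=0$ if $k$ is odd. If $k$ is even, $\nu$ is a fixed closed anti-invariant $1$-form on the complement of the two preimages of $p$. We choose it to have non-zero periods around them, which is possible as $\tS$ is connected.

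Use $\omega'$ inside the collar and $\omega+r\nu$ outside, and interpolate by cutting off $h$. This defines a half-translation surface that depends continuously on the divisor $\sum k_jz_j$. It tends to $X$ as the $z_j$ tend to $0$.

Surfaces of a hyperelliptic component cannot tend to $X$ in this way. Otherwise $X$ would have a hyperelliptic involution preserving $q$. It would fix each singularity, so all orders would be even. Then $p$ would be a Weierstrass point and $q$, having divisor $(4g-4)p$, would be a square.

By Theorem \ref{thm:components}, we therefore obtain $\CC$ by breaking up any surface in a suitable basic component $\CC_0$. We take $\CC_0$ in $\Q(5,-1)$ if $g=2$, in $\Q(9,-1)$ for the exceptional strata of genus three, and in $\Q(4g-4)$ otherwise.

(1) If a cylinder curve separates, the orders on each side add up to $2$ modulo $4$, by Gauss--Bonnet. So no cylinder curve of $\CC_0$ separates. The three cylinders of Lemma \ref{lem:pillow}(1) persist when the zero is broken up.

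(3) Here $\CC_0\subseteq\Q(k)$, with $k=4g-4$. On a one-cylinder surface of $\CC_0$ every letter is a closed curve. Fix a top duplicate $\alpha$ and a bottom duplicate $\beta$. The letters between the two occurrences of $\alpha$ form a loop with holonomy $-1$, so one of them, $s$, has holonomy $-1$. By adjusting $\alpha$ and $\beta$, we make $s$ arbitrarily short while all other saddle connections have length at least $1$.

The angles on the two sides of $s$ are $(\kappa_i+1)\pi$, where $\kappa_1+\kappa_2=k$ and both $\kappa_i$ are odd. The two collars of $s$ are isometric to pieces of Euclidean cones of angles $\kappa_i\pi$. Extending them to infinity, we see that a neighbourhood of $s$ is part of $(\C^*,\lambda w^{-\kappa_1-2}(w-1)^kdw^2)$, with $\lambda$ small. Replace it by the corresponding part of
\[
\Big(\C^*,\ \lambda w^{-\kappa_1-2}\prod\nolimits_j(w-w_j)^{k_j}dw^2\Big),
\]
where the $k_j$ are the orders of $\CC$. Poles of odd order have no local invariant, so the two ends are still cones of angles $\kappa_i\pi$. The gluing is thus possible for all $(w_j)$ in a given compact subset of $(\C^*)^{|\Sigma|}$, if $\lambda$ is small enough. It depends on the choice of one of $\kappa_i$ horizontal rays at each end. Letting all $w_j$ tend to $1$ shows, as above, that the surfaces with distinct $w_j$ lie in $\CC$.

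Now move one point $w_j$ around the origin $\kappa_1\kappa_2$ times. The chosen rays return to themselves, so we obtain a loop in $\CC$. Its monodromy is supported in the annulus, whose core has holonomy $-1$. The double cover of the annulus has coordinate $\sqrt w$, and $\kappa_1\kappa_2$ is odd. Hence the loop induces the swap at $w_j$.

(2) The group $\Gamma$ contains lifts of all order-preserving braids of the points $z_j$. If $O=\emptyset$, these and the swaps from (3) generate $\Aut(\tSig)$. If $O\neq\emptyset$, some $z_j$ has odd order. The twist around this point and a point of even order induces the swap at the latter. So we obtain all elements of $\Aut(\tSig)$ that fix the pole of $X$, if there is one. By Theorem \ref{thm:root}, $\Gamma$ is transitive on the poles, so we obtain all of $\Aut(\tSig)$.
\end{proof}

\section{Groups generated by transvections}\label{sec:alg}

Let $V$ be a lattice with a non-degenerate integral alternating form $(\cdot,\cdot)$, whose dual lattice satisfies $2V^*\subseteq V$. Then $V$ is the orthogonal sum of some number $r$ of unimodular planes and of a lattice $V_2$ whose form is twice a unimodular one. Let $\Sp^\sharp(V)$ be the group of isometries acting trivially on $V^*/V$. It contains the transvections $T_v(w)=w+(w,v)v$, for $v\in V$.

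A vector $v$ is \emph{unimodular} if $(v,V)=\Z$. A pair $x,y$ is \emph{hyperbolic} if $(x,y)=1$. Given such a pair, we write $U=\Z x+\Z y$ and $V=U\oplus W$, with $W=U^\perp$. Recall that $T_x$ and $T_y$ generate $\SL(U)$. For $(s,w)=0$, put $E_{s,w}(v)=v+(v,s)w+(v,w)s$. Then $T_s$, $T_w$ and $E_{s,w}$ commute, and
\begin{equation}\label{eq:eichler}
T_{s+w}=T_sT_wE_{s,w},\qquad E_{s,w}E_{s,w'}=E_{s,w+w'}T_s^{(w',w)}.
\end{equation}

The first two steps of the next proof are a version of Janssen's reduction modulo $2$ \cite{Jan}.

\begin{lem}\label{lem:triple}
Let $G\leq\Sp^\sharp(V)$, $D=\{v\in V:T_v\in G\}$ and $z\in2V^*$. Assume that:
\begin{itemize}
\item $D$ contains a hyperbolic pair $x,y$, and the elements of $D$ with primitive $U$-component generate $V$;
\item there are unimodular $v_1,v_2\in D$ with $(x,v_i)$ even and $x+v_1+v_2\in2V+\Z z$.
\end{itemize}
Then, for each unimodular $v$, either $v\in D$ or $D$ contains a unimodular vector in $v+z+2V$. If both hold for some $v$, in particular if $z=0$, then $D$ contains all unimodular vectors.
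\end{lem}

\begin{proof}
The $U$-component of $z$ lies in $2U$, so we may assume that $z\in W$. The set $D$ is $G$-invariant. Let $M=\{e\in W:x+e\in D\}$. For primitive $u\in U$, we have $u+e\in D$ if and only if $e\in M$. Thus $0\in M=-M$, and $M$ generates $W$.

\emph{Step 1.} For $e,f\in M$ and $n\in\Z$, the set $D$ contains
\[
T_{\pm x+ny+f}(x+e)=x+e+\big(n+(e,f)\big)(\pm x+ny+f).
\]
The minus sign and $n=2-(e,f)$ give $e+2f\in M$. Hence $M+2W=M$. If $(e,f)$ is even, the plus sign and $n=1-(e,f)$ give $e+f\in M$.

\emph{Step 2.} Let $v=u+e$ be unimodular, with $u\notin2U$. Using $\SL(U)$, assume that $u=my$ with $m$ odd. Write $(e,W)=n\Z$, so that $\gcd(m,n)=1$. Choose $f\in2W\subseteq M$ with $(e,f)=2n$. Then $T_{x+f}v$ has the primitive $U$-component $(2n-m)x+my$, and its $W$-component lies in $e+2W$. So $v\in D$ if and only if $e\in M$.

If instead $u\in2U$, then $(e,f)$ is odd for some $f\in M$, and applying $T_{x+f}$ brings us to the previous case. In particular, every unimodular vector is $G$-equivalent to one of the form $x+e$.

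\emph{Step 3.} We use bars for images in $V/(2V+\Z z)$. Let $\Delta$ be the image of the set of unimodular vectors of $D$. If two elements of $\Delta$ pair to $1$, their sum is in $\Delta$. By Step 2, for $u\in\bar U\setminus\{0\}$ and $e\in\bar W$, we have $u+e\in\Delta$ if and only if $e\in\bar M$.

Put $P=\bar M\cap\Delta$, and let $e\in\bar M$ and $f\in P$. Then $e+f\in\bar M$: add $x+e$ to $y+f$ if $(e,f)=0$, and to $f$ if $(e,f)=1$. In the latter case we also get $e\in P$, by adding $x+e+f$ to $x+f$.

One of $\bar v_1,\bar v_2$ is orthogonal to $y$. Call it $f$. It lies in $\bar W$ and the other one is $x+f$, so $f\in P$. As $f$ comes from a unimodular vector, some $e_1\in\bar M$ has $(e_1,f)=1$, and then $e_1\in P$. For any $e\in\bar M$, both $e$ and $e+e_1$ lie in $\bar M$. One of them pairs to $1$ with $f$, and so lies in $P$. Therefore $P$ spans $\bar W$. Since $\bar M+P\subseteq\bar M$, we conclude that $\bar M=\bar W$.

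So $M$ contains $e$ or $e+z$, for each $e\in W$. As $G$ fixes $z$ modulo $2V$, this proves the first assertion. If both alternatives hold for some $v$, then $M$ contains some pair $e,e+z$. Step 1 then gives $z\in M$ and $M+z=M$, so $M=W$.
\end{proof}

\begin{lem}\label{lem:gen}
Let $r\geq1$ and let $G_0$ be generated by the $T_v$ with $v$ unimodular. Then $G_0$ is transitive on hyperbolic pairs, and $e\mapsto T_e$ induces a surjective homomorphism $W/2W\to\Sp^\sharp(V)/G_0$. If $r\geq2$, then $G_0=\Sp^\sharp(V)$.
\end{lem}

\begin{proof}
The moves of Step 2 take any unimodular vector to some $y+e$. Then $T_{x+e}$ takes it to $y-x$, and $\SL(U)$ takes this to $x$. Next let $(x,y')=1$. A power of $T_x$ takes $y'$ to some $y+e$, and $T_x^{-1}T_{x+e}$ takes this to $y$. These last maps fix $x$, which proves transitivity.

By induction on $r$, we get $\Sp^\sharp(V)=G_0\Sp^\sharp(V_2)$. The group $\Sp^\sharp(V_2)$ is the level-two congruence subgroup for the halved form. It is generated by the squares of the transvections for that form \cite[Ch.~II, Appendix to \S5]{Mum}, that is, by the $T_e$ with $e\in V_2$.

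For $e\in W$, the vector $x+e$ is unimodular. By \eqref{eq:eichler}, $T_e\equiv E_{x,e}^{-1}$ modulo the normal subgroup $G_0$, and this is a homomorphism in $e$. It kills $2W$ because $T_e=T_{-e}$. If $r\geq2$, then $W$ is generated by unimodular vectors, so the homomorphism is trivial.
\end{proof}

Now let $H$ be a unimodular symplectic lattice of rank $2g$. Let $Q\colon H\to\Z/4$ satisfy $Q(v+w)=Q(v)+Q(w)+2(v,w)$, and assume that $\eta=Q\bmod2$ is non-zero. Put $V=\ker\eta$. Then $\vartheta=Q/2$ is a quadratic form on $V/2V$. Call $v\in V$ \emph{admissible} if it is unimodular in $V$ and $\vartheta(v)=1$. The corresponding transvections generate a normal subgroup $G_Q$ of $\Stab(Q)\leq\Sp(H)$.

\begin{lem}\label{lem:Q}
The index of $\Stab(Q)$ in $\Sp(H)$ is $2^{2g}(2^{2g}-1)$. If $g\geq4$, then $G_Q=\Stab(Q)$. If $g=3$, then $G_Q$ is the kernel of a character $\psi\colon\Stab(Q)\to\{\pm1\}$ with $\psi(T_{2b})=-1$ whenever $\eta(b)=1$.
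\end{lem}

\begin{proof}
If $\eta(b)=1$, then $z=2b$ lies in $2V^*$ and $\vartheta(z)=1$. So adding $z$ to a vector changes the value of $\vartheta$. We can therefore split off admissible hyperbolic pairs $x_i,y_i$, for $1\leq i\leq g-1$. The remaining plane has a hyperbolic basis $a,b$ with $\eta(a)=0$. Replacing $a$ by $a+2b$ and changing both signs if needed, we get $Q(a)=2$ and $Q(b)=1$. Thus the $2^{2g}(2^{2g}-1)$ forms with $\eta\neq0$ are all equivalent. Note that $V_2=\Z a+\Z\,2b$.

The transitivity argument of Lemma \ref{lem:gen} applies to admissible hyperbolic pairs and uses only admissible transvections. Indeed, the vector $f$ in the second case of Step 2 can be chosen with $\vartheta(f)=0$, by adding $z$. Hence $\Stab(Q)$ is generated by $G_Q$ and the stabilizer of $Q$ on the plane $\Z a+\Z b$. There $Q(ma+nb)=2(m+n+mn)-n$, and the first term is $\SL(2,\Z)$-invariant. So this stabilizer is the congruence group $\Gamma_1(4)$, which is generated by $T_a$ and $T_b^4=T_{2b}$.

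Let $g\geq3$ and $s=x_1+x_2$, so that $\vartheta(s)=0$. The orthogonal complement of $s$ and $y_1$ in $V$ is $V'=U'\oplus V_2$, with $U'$ unimodular of rank $2g-4$. If $w\in V'$ is admissible, so are $w\pm s$. Hence $T_s^2=T_{w+s}T_{w-s}T_w^{-2}\in G_Q$. By \eqref{eq:eichler}, the map $w\mapsto Y_w=E_{s,w}T_s^{\vartheta(w)}$ is a homomorphism on $V'$ modulo $T_s^2$. Moreover, $Y_w=T_{s+w}T_w^{-1}$ when $\vartheta(w)=1$. So $L=\{w\in V':Y_w\in G_Q\}$ is a subgroup containing all admissible vectors of $V'$.

These include all $u+e$ with $u\in U'$ primitive, $e\in V_2$ and $\vartheta(e)=1+\vartheta(u)$. Taking differences, we see that $L$ contains the kernel of the additive map $\vartheta|_{V_2}$. If $g\geq4$, choose orthogonal $u,u'\in U'$ with $u,u',u+u'$ primitive. Combining the three corresponding vectors gives $e\in L\cap V_2$ with $\vartheta(e)=1$, so $V_2\subseteq L$.

For $e\in\{a,2b\}$, the vector $s+e$ is admissible, so $T_e\equiv Y_e^{-1}$ modulo $G_Q$. Thus $T_a\equiv T_{2b}$ has order at most two modulo $G_Q$, and it is trivial if $g\geq4$.

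It remains to construct $\psi$ when $g=3$. Embed $(V/2V,\vartheta)$ in a non-degenerate quadratic space $E$ over $\F_2$. Each element of $\Sp^\sharp(V)$ has the form $w\mapsto w+\sum(w,v_i)v_i'$, for a unique tensor $\sum v_i\otimes v_i'\in V\otimes V$. The same formula defines an action on $E$. In it, the generators $T_v$ of $\Stab(Q)$, with $\vartheta(v)=1$, act as orthogonal reflections. The Dickson invariant of $\mathrm{O}(E)$ thus gives a character equal to $-1$ on all of them.

A second character comes from the action on $V/2V^*\cong\F_2^4$ and the sign of $\Sp(4,\F_2)\cong S_6$. It equals $-1$ on $T_v$ for $v$ unimodular, and $+1$ on $T_{2b}$. The product $\psi$ of the two characters is trivial on $G_Q$ and equals $-1$ on $T_{2b}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first describe the invariants and the group generated by cylinder twists. We then treat non-hyperelliptic components of genus at least two, components of lower genus, hyperelliptic components, and the strata $\Q(8)$ and $\Q(4,4)$. All the groups listed in the theorem visibly have finite index.

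\subsection{Lattices and invariants}\label{ss:lattices}
For $v\in H_1(\tS;\Z)$, let $v^+$ be its image in $H^+$ and let $v^-=v-\iota v$. These vectors form lattices $V^\pm\subseteq H^\pm$. We give $V^+$ the intersection form and $V^-$ half the intersection form. Then
\[
(v^\pm,w^\pm)=v\cdot w\pm v\cdot\iota w,
\]
so both forms are integral and they agree modulo $2$. By Poincar\'e duality, $(V^-)^*=H^-$. The standard picture of a double cover gives the following description.
\begin{itemize}
\item If $O\neq\emptyset$, then $V^+=H^+$, and $V^-$ has $r=g$. The quotient $H^-/V^-$ is generated by the closed lifts of arcs joining two points of $O$. Taking endpoints identifies it, equivariantly, with the even subsets of $O$ modulo $O$.
\item If $O=\emptyset$, then $V^+=\ker\eta$ and $V^-=H^-$. Both have $r=g-1$. Moreover, $(V^+)^*=H^++\Z a/2$, and so $\Sp^\sharp(V^+)=\ker\chi$.
\end{itemize}
The first description and Proposition \ref{prop:rv} give the upper bound on $\RV^-$ in the non-hyperelliptic case.

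For a simple closed curve $\gamma\subset S^\circ$, let $\mathrm{w}(\gamma)$ be its winding number relative to the horizontal line field, counted in half-turns. The rule $Q(\gamma)=\mathrm{w}(\gamma)+2$ extends to a $\Gamma$-invariant map $Q\colon H_1(S^\circ;\Z)\to\Z/4$ with $Q(v+w)=Q(v)+Q(w)+2\,v\cdot w$. Indeed, $Q$ is twice Johnson's form \cite{Joh} for a vector field on $S^\circ$, plus the cohomology class comparing that field with the line field. Its reduction modulo $2$ is the holonomy $\eta$, an invariant already used by Walker \cite{Wal}.

A small loop $\delta_i$ around a singularity of order $k_i$ has $Q(\delta_i)=\pm k_i$. So $\eta$ descends to $H^+$ if all orders are even, and $Q$ descends if they are all divisible by $4$.

\begin{lem}\label{lem:chi}
Let $O=\emptyset$ and choose one preimage of each zero $p_i$. For $f\in\Gamma$, put $s_i=0$ if the chosen preimage of $p_i$ is the image of a chosen point, and $s_i=1$ otherwise. Then $\chi(f)\equiv\sum s_ik_i/2\pmod2$.
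\end{lem}

\begin{proof}
The cover and the chosen points define a class in $H^1(S,\Sigma;\F_2)=H_1(S^\circ;\F_2)$. Lift it to $a\in H_1(S^\circ;\Z)$. Changing the choice at $p_i$ adds $\delta_i$, so $fa=a+\sum s_i\delta_i+2v$ for some $v$. By definition, $\chi(f)=\eta(v)$. The equality $Q(fa)=Q(a)$ reads $\sum s_ik_i+2\eta(v)\equiv0\pmod4$.
\end{proof}

A simple closed curve $\gamma$ with trivial holonomy defines vectors $\gamma^\pm\in V^\pm$, up to sign, through either of its lifts. The product of the twists along its two lifts acts on $H^\pm$ as $T_{\gamma^\pm}$, up to inversion. Let $\Tw^\pm\leq\RV^\pm\cap\Sp^\sharp(V^\pm)$ be the groups generated by the cylinder twists. They are normalized by $\Gamma$.

\begin{lem}\label{lem:span}
If $c$ is a non-separating cylinder curve, then $G=\Tw^\pm$ satisfies the first hypothesis of Lemma \ref{lem:triple} with $x=c^\pm$. In particular, $c^\pm$ is unimodular. Such a curve exists if $g\geq1$.
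\end{lem}

\begin{proof}
Existence follows from Lemma \ref{lem:pillow}(2), since $V^+\neq0$. Realize $c$ as in Lemma \ref{lem:one}, choose a mixed letter $\mu_0$ and put $y=\gamma_{\mu_0}^\pm$. Let $V_0$ be generated by the elements of $D$ with primitive $U$-component. It contains $x$ and all $\gamma_\mu^\pm$.

Each of $\gamma_{\alpha\beta},\gamma'_{\alpha\beta}$ cuts the cylinder into two rectangles. Its algebraic intersection with another curve counts, with signs, the passages of that curve through letters joining the two rectangles. The letter $\mu_0$ joins the two rectangles for exactly one of the two curves, say $\gamma_{\alpha\beta}$. The pairings of $\gamma_{\alpha\beta}^+$ with $x$ and $y$ are then $0$ and $\pm1$. Those of $\gamma_{\alpha\beta}^-$ are $\pm2$ and an odd number. So $\gamma_{\alpha\beta}^\pm\in V_0$. By Lemma \ref{lem:pillow}(2), it remains to consider $\gamma'=\gamma'_{\alpha\beta}$.

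In the minus case, apply $1-\iota$ to lifts of $\gamma_{\alpha\beta}$ and $\gamma'$. In the dual graph, both results are the sum of the four edges above $\alpha$ and $\beta$. Their difference is thus an anti-invariant combination of the two cores. The cores are independent, as one sees by pairing with the lifts of $\gamma_{\mu_0}$. So the difference is a multiple of $x$, and $(\gamma')^-\in V_0$.

In the plus case, $e=(\gamma')^+$ is orthogonal to $x$ and $y$. If $\gamma'$ separates, then $e=0$. Otherwise some letter other than $\alpha,\beta$ joins its two rectangles. Then $(v,e)=\pm1$ for one of the vectors $v=\gamma_\mu^+$, $\gamma_{\alpha'\beta}^+$ or $\gamma_{\alpha\beta'}^+$. Both $v$ and $T_ev=v\pm e$ lie in $D$ and have primitive $U$-component, so $e\in V_0$.
\end{proof}

\subsection{Non-hyperelliptic components of genus at least two}\label{ss:high}
Take the curves $c_1,c_2,c_3$ of Proposition \ref{prop:nonhyp}(1). Their sum is $2v$ for some $v\in H_1(S^\circ;\Z)$. In particular $\sum c_i^+\in2H^+$. The sum of their lifts differs from the transfer of $v$ by an element of the kernel of $H_1(\tS^\circ;\Z)\to H_1(S^\circ;\Z)$. This kernel is $(1-\iota)H_1(\tS^\circ;\Z)$, because $H_2(\Z/2;\Z)=0$. Applying $1-\iota$, we get $\sum c_i^-\in2V^-$.

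By Lemma \ref{lem:span}, we can apply Lemma \ref{lem:triple} with $z=0$ to $\Tw^-$, and also to $\Tw^+$ if $O\neq\emptyset$. We have $r\geq2$, since $O=\emptyset$ forces $g\geq3$. Lemma \ref{lem:gen} gives $\Tw^-=\Sp^\sharp(V^-)$, and $\Tw^+=\Sp(H^+)$ if $O\neq\emptyset$.

By Proposition \ref{prop:nonhyp}(2), each order-preserving permutation of $O$ is induced by an element of $\Gamma$ fixing the rest of $\tSig$. This element has $\varepsilon=1$. With Proposition \ref{prop:rv}, this completes the description of $\RV^-$.

Now let $O=\emptyset$. Then $2H^+=2V^++\Z z$, where $z=2b$ and $\eta(b)=1$. Apply Lemma \ref{lem:triple} to $\Tw^+$ with this $z$.

\emph{All orders divisible by $4$.} The group $\Tw^+$ preserves $\vartheta$, so the unimodular vectors of $D$ are admissible. As $\vartheta(z)=1$, the lemma shows that $D$ contains every admissible vector. Hence
\begin{equation}\label{eq:sandwich}
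G_Q\leq\RV^+\leq\Stab(Q).
\end{equation}
Lemma \ref{lem:Q} settles the case $g\geq4$. Genus three is treated in Section \ref{ss:three}.

\emph{Some order congruent to $2$ modulo $4$.} Let $f$ be given by Proposition \ref{prop:nonhyp}(3) at a zero of such an order. It acts as $T_b^m$ with $\eta(b)=1$. It preserves $\eta$, and $\chi(f)=1$ by Lemma \ref{lem:chi}, so $m\equiv2\pmod4$. The unimodular vectors of $D$ generate $V^+$, so one of them, $v$, has $(v,b)$ odd. Then $fv$ lies in $D$ and in $v+z+2V^+$. Lemmas \ref{lem:triple} and \ref{lem:gen} give $\Tw^+=\Sp^\sharp(V^+)=\ker\chi$.

It remains to decide whether some element of $\Gamma$ fixes $\tilde p_0$ and has $\varepsilon=1$ and $\chi=1$. By Lemma \ref{lem:chi} and Proposition \ref{prop:nonhyp}(2), this is a question about $\Aut(\tSig)$. Suppose that the zeros other than $p_0$ have distinct orders, all congruent to $2$ modulo $4$. Then the stabilizer of $\tilde p_0$ is generated by the swaps at these zeros, and $\varepsilon=(-1)^\chi$ on it. So $\RV^+=\ker\chi$.

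Otherwise, the stabilizer contains an element with $\varepsilon=-1$ and $\chi=0$. Take the swap at a zero of order divisible by $4$, or the exchange of two zeros of equal order that respects the chosen preimages. The number of orders congruent to $2$ modulo $4$ is even, so the stabilizer also contains a swap with $\varepsilon=-1$ and $\chi=1$. The product of these two elements shows that $\RV^+=\Stab(\eta)$.

\subsection{Genus zero and one}\label{ss:low}
For the minus group it suffices, as above, to show that $\Gamma\to\Aut(\tSig)$ is onto and that $\RV^-$ contains $\Sp^\sharp(V^-)$. We use A'Campo's theorem \cite{AC}: for a double cover of the sphere, the lifts of the mapping classes fixing every branch point act on homology as the full level-two congruence subgroup.

If $g=0$, the singularities can be moved freely. So $\Gamma$ consists of all lifts of order-preserving mapping classes. Here $V^-=2H^-$, and the elements fixing $\Sigma$ act as $\Sp^\sharp(V^-)$ by A'Campo's theorem. The twist around a singularity of even order and a pole has a lift supported in a disc. This lift induces a swap and acts trivially on $H^-$. We can use these lifts to correct the action on $\tSig$, and both claims follow.

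Let $g=1$, and let $\CC$ be different from the hyperelliptic strata $\Q(2,-1,-1)$ and $\Q(1,1,-1,-1)$. Then $|O|\geq4$. Lemma \ref{lem:span} gives $\Tw^+=\SL(2,\Z)$. In $V^-$ all pairings within $W$ are even. Step 1 of Lemma \ref{lem:triple}, which uses only the first hypothesis, then gives $M=W$. By Step 2, $\Tw^-$ contains $G_0$.

On a fixed elliptic curve $E$, the positions of the $n$ singularities are subject to the single equation $\sum k_ip_i=0$. Some $k_i$ equals $-1$, so the solutions form a copy of $E^{n-1}$, in which the loci $p_i=p_j$ are smooth divisors. Two of them can share a component only if $(k_1,\dots,k_n)$ is a linear combination of two differences of basis vectors. This happens only for the two excluded strata and the empty stratum $\Q(1,-1)$. So any two singularities can collide while the others stay distinct. Hence $\Gamma$ contains the lifts of the twist around some disc containing just these two points, and of the half-twist if their orders agree. It follows that $\Gamma\to\Aut(\tSig)$ is onto.

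When both points are in $O$, this twist gives $T_e\in\RV^-$, where $e$ is twice the lift of an arc joining them. As $|O|\geq4$, there are two curves with trivial holonomy that avoid the disc and meet once. So $e$ is orthogonal to a hyperbolic pair. By Lemma \ref{lem:gen}, an element of $G_0$ moves $e$ into $W$, without changing $e/2\in H^-/V^-$. These classes generate $H^-/V^-\cong W/2W$. The same lemma now gives $\Sp^\sharp(V^-)\leq\RV^-$.

\subsection{Hyperelliptic components}\label{ss:hyp}
The surface $\tS$ is a Galois cover of the sphere, with group $\{1,\iota,\iota',\iota\iota'\}$. Its quotients by $\iota$, $\iota'$ and $\iota\iota'$ are $S^+$, $S^-$ and a sphere. This identifies $H^-\otimes\mathbb{Q}$ with $H_1(S^-;\mathbb{Q})$. The set $\tSig$ consists of the two preimages of $x_1$ and the two preimages of $x_2$.

The stabilizer of $\tilde p_0$ lies in the subgroup $\Gamma'\leq\Gamma$ of all lifts of the mapping classes of the sphere that fix $x_1$ and $x_2$ and permute the $N$ poles. By A'Campo's theorem, $\Gamma'$ acts on $H_1(S^\pm;\Z)$ as $A^\pm$. Let $s=(s_1,s_2)\colon\Gamma'\to(\Z/2)^2$ record the action on the two pairs of preimages. The conditions of Proposition \ref{prop:rv} say that $s_i=0$ whenever $m_i$ is even or $x_i$ lies below the root.

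The twist around $x_i$ and one of the poles has a lift $t_i$ that exchanges only the preimages of $x_i$. On the one of $S^\pm$ that is unbranched at $x_i$, it is supported in a disc. So $t_i$ acts trivially on $H_1(S^+)$ if $m_i$ is odd, and on $H_1(S^-)$ if $m_i$ is even. Moreover, $\iota$ acts trivially on $H_1(S^+)$, and $s_i(\iota)=1$ exactly when $m_i$ is even. Likewise $\iota'$ acts trivially on $H_1(S^-)$, and $s_i(\iota')=1$ exactly when $m_i$ is odd.

Unless both $m_i$ are odd, we can thus change $s$ arbitrarily without changing the action on $H_1(S^-)$. If both are odd, there is only one condition, and we can meet it using $\iota'$. So $\RV^-=A^-$. In the same way $\RV^+=A^+$, unless both $m_i$ are even. In that case the condition is $s=0$, and $\chi=s_1+s_2$ by Lemma \ref{lem:chi}. Since $s(\iota)=(1,1)$, we get $\RV^+=A^+\cap\ker\chi$.

\subsection{The strata $\Q(8)$ and $\Q(4,4)$}\label{ss:three}
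Let $\Gamma'\leq\Gamma$ be the subgroup fixing $\Sigma$ pointwise. We prove that, on $\Gamma'$,
\begin{equation}\label{eq:psi}
\psi=1\ \text{ for }\Q(8),\qquad \psi=\varepsilon\ \text{ for }\Q(4,4).
\end{equation}
Together with \eqref{eq:sandwich} and Proposition \ref{prop:rv}, this gives $\RV^+=G_Q$. The identities hold for $\iota$. They also hold for cylinder twists: in these strata no cylinder curve separates, so all of them are admissible by Lemma \ref{lem:span}.

A quadratic differential on a smooth plane quartic is cut out by a conic. If the conic is smooth, we normalize it to $C=XZ-Y^2$. We place the zeros at $p=[1:0:0]$ and, for $\Q(4,4)$, at $p'=[0:0:1]$. The quartic then has an equation
\[
F=CG+\lambda L=0,
\]
where $G$ is a quadratic form, and $L=Z^4$ or $L=X^2Z^2$ respectively. In affine coordinates $(u,v)$, the differential is a multiple of $C\,(dv/F_u)^2$.

By Bertini's theorem, $F$ is smooth for general $(G,\lambda)\in\C^7$. These parameters map onto a Zariski open subset of the projectivized stratum with labelled zeros, and this subset is their quotient by a connected group. So $\Gamma'$ is generated by $\iota$ and by the monodromies of meridians of the hypersurface of singular $F$. We examine its components.

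\emph{Quartics with a singular point off the conic.} Our linear system embeds the complement of the conic, so these quartics lie on the dual variety, which is irreducible. When it is a hypersurface, its general member has a single node \cite{Kat}. The differential has double poles on both branches of the node. So the vanishing cycle is a cylinder curve, and the monodromy is a cylinder twist.

\emph{The hyperplane $\lambda=0$.} The general member is a union of two transverse conics. The monodromy is the product of the twists along the four vanishing cycles. On the conic $G=0$, the limiting differential has four simple poles, so it is a pillowcase. Three of its cylinders form a lantern with the vanishing cycles, and they persist on nearby surfaces. By the lantern relation, the monodromy is a product of three cylinder twists, up to $\iota$.

\emph{The hyperplane $G(p)=0$, and symmetrically $G(p')=0$ for $\Q(4,4)$.} For $\lambda\neq0$, these are the only ways to have a singular point on the conic. Let $k$ be the order of $p$, and put $t=G(p)$. In the chart $X=1$ with coordinates $u=C$ and $v=Y$,
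\[
F=u\big(t+h(u,v)\big)+\lambda v^k,
\]
where $h(0,0)=0$ and, generically, $h_v(0,0)\neq0$. For $t=0$ there is a node at $p$. For small $t$, the nearby critical point of $F$ has $v$ of order $t$ and $u$ of order $t^{k-1}$, and the critical value vanishes to order $k$ in $t$. So the monodromy acts on $H^+$ as $T_b^{\pm k}$, where $b$ is the vanishing cycle.

On the branch of the node transverse to the conic, the limiting differential has a simple pole. Hence $\eta(b)=1$, and $\psi=(-1)^{k/4}$ by Lemma \ref{lem:Q}. This proves \eqref{eq:psi} for $\Q(8)$. For $\Q(4,4)$, the leading term of the differential at $p$ is $-\lambda t^{-3}v^4dv^2$. Its square root changes sign as $t$ goes around $0$, while nothing of the kind happens at $p'$. So the monodromy induces a single swap, and $\varepsilon=-1=\psi$.

This proves \eqref{eq:psi} and completes the proof of Theorem \ref{thm:main}. \qed

\section{Monodromy groups and labelled Rauzy classes}\label{sec:cor}

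\begin{proof}[Proof of Corollary \ref{cor:monodromy}]
The upper bounds were obtained in Section \ref{ss:lattices}. The images of $\Gamma$ contain $\RV^\pm$, and $\Gamma\to\Aut(\tSig)$ is onto by Proposition \ref{prop:nonhyp} and Section \ref{ss:low}. This gives the minus group. If all orders are even and some order is congruent to $2$ modulo $4$, then $\chi$ is non-trivial on $\Gamma$ by Lemma \ref{lem:chi}. Finally, Section \ref{ss:three} shows that $\psi$ is non-trivial on $\Gamma$ for $\Q(4,4)$ and trivial for $\Q(8)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
The ratio is the order of the group of all $\sigma$ such that $\sigma\pi$ lies in the labelled class of $\pi$. By Lemma \ref{lem:alt}, this group contains the alternating group. By Theorem \ref{thm:root} and Proposition \ref{prop:rv}, it is the symmetric group exactly when $\varepsilon$ is non-trivial on the stabilizer of $\tilde p_0$ in $\Gamma$.

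If all singularities other than $p_0$ have odd order, then $\varepsilon=1$ on this stabilizer, by definition. Otherwise, consider the swap at a singularity of even order other than $p_0$. It is induced by an element of $\Gamma$, by Proposition \ref{prop:nonhyp} and Sections \ref{ss:low} and \ref{ss:hyp}. This element fixes $\tilde p_0$ and has $\varepsilon=-1$.
\end{proof}

\begin{thebibliography}{BCGGM19}

\bibitem[A'C79]{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).

\bibitem[AMY18]{AMY} A. Avila, C. Matheus and J.-C. Yoccoz, \emph{Zorich conjecture for hyperelliptic Rauzy--Veech groups}, Math. Ann. 370 (2018).

\bibitem[AV07]{AV} A. Avila and M. Viana, \emph{Simplicity of Lyapunov spectra: proof of the Zorich--Kontsevich conjecture}, Acta Math. 198 (2007).

\bibitem[BCGGM19]{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. 6 (2019).

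\bibitem[BDGGS21]{BDGGS} M. Bell, V. Delecroix, V. Gadre, R. Guti\'errez-Romo and S. Schleimer, \emph{Diagonal flow detects topology of strata}, arXiv:2101.12197.

\bibitem[Boi12]{Boi12} C. Boissy, \emph{Classification of Rauzy classes in the moduli space of Abelian and quadratic differentials}, Discrete Contin. Dyn. Syst. 32 (2012).

\bibitem[Boi13]{Boi13} C. Boissy, \emph{Labeled Rauzy classes and framed translation surfaces}, Ann. Inst. Fourier 63 (2013).

\bibitem[BL09]{BL} C. Boissy and E. Lanneau, \emph{Dynamics and geometry of the Rauzy--Veech induction for quadratic differentials}, Ergodic Theory Dynam. Systems 29 (2009).

\bibitem[CS23]{CS} A. Calderon and N. Salter, \emph{Framed mapping class groups and the monodromy of strata of Abelian differentials}, J. Eur. Math. Soc. 25 (2023).

\bibitem[CM14]{CM} D. Chen and M. M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

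\bibitem[Gut17]{Gut17} R. Guti\'errez-Romo, \emph{Simplicity of the Lyapunov spectra of certain quadratic differentials}, arXiv:1711.02006.

\bibitem[Gut19]{Gut19} R. Guti\'errez-Romo, \emph{Classification of Rauzy--Veech groups: proof of the Zorich conjecture}, Invent. Math. 215 (2019).

\bibitem[Jan83]{Jan} W. A. M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. 266 (1983).

\bibitem[Joh80]{Joh} D. Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. 22 (1980).

\bibitem[Kat73]{Kat} N. Katz, \emph{Pinceaux de Lefschetz: th\'eor\`eme d'existence}, SGA 7 II, Expos\'e XVII, Lecture Notes in Math. 340, Springer, 1973.

\bibitem[KZ03]{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).

\bibitem[Lan04]{Lan04} E. Lanneau, \emph{Hyperelliptic components of the moduli spaces of quadratic differentials with prescribed singularities}, Comment. Math. Helv. 79 (2004).

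\bibitem[Lan08]{Lan08} E. Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[Mum83]{Mum} D. Mumford, \emph{Tata lectures on theta I}, Birkh\"auser, 1983.

\bibitem[Wal08]{Wal} K. C. Walker, \emph{Connected components of strata of quadratic differentials over Teichm\"uller space}, arXiv:0805.0434.

\end{thebibliography}

\end{document}
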